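\documentclass[prl,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\cG}{{\cal G}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}


\title{Exact law for the onset of acoustic phonon scattering\\
in strongly disordered solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Brillouin line of a harmonic solid with short-ranged elastic and mass
disorder of any finite contrast is derived without expanding in the disorder.
At small wave vector it is proved to be a Lorentzian of half-width $A\Omega^4$.
The coefficient $A$ is given, with no adjustable constant, by the
sample-to-sample variances of the density and of the relaxed static moduli.
Nonaffine motion and local resonances enter only through static quantities,
and an asymptotic exponent above 4 requires that these variances vanish.
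\end{abstract}

\maketitle

Why sound in glasses becomes strongly scattered in the THz range is still
disputed.
Using inelastic x-ray scattering, Ruffl\'e {\em et al.} found that the
half-width $\Gamma$ of longitudinal waves in densified silica grows as a high
power $\alpha$ of their frequency $\Omega$ \cite{Ruf03}.
Their fits gave $\alpha=4.21\pm0.15$, or $5.7\pm1.0$ without the highest point,
and they favored resonance with boson-peak modes over Rayleigh scattering.
Later measurements \cite{Exp} and simulations \cite{Sim} mostly support
$\alpha=4$, although an extra logarithm has been proposed \cite{Gel16}.
Both soft-potential models \cite{Buc92} and fluctuating elasticity
\cite{Sch07} produce this exponent.
The debate has therefore moved to the {\em coefficient} of $\Omega^4$.

On that point the evidence looks contradictory.
A microscopic version of fluctuating elasticity underestimates the simulated
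damping by two orders of magnitude \cite{Car19}.
Szamel and Flenner traced the deficit to nonaffine displacements, using an
expression that requires the eigenmodes of the sample and from which the fourth
power emerges only numerically \cite{Sza22}.
Yet Kapteijns {\em et al.} observed in two dimensions that the damping is
proportional to the sample-to-sample variance of the shear modulus
\cite{Kap21}.
They fitted the constant of proportionality and asked whether it is universal.
Recent work uses the relation as a scaling law \cite{Ler26}.
The rigorous results known to us do not decide the matter.
Those that reach the damping time assume {\em weak} disorder
\cite{Luk07,Bla25}.
At finite contrast, homogenization describes a three-dimensional wave for fewer
than $1/\varepsilon$ periods, $\varepsilon$ being the ratio of the disorder
range to the wavelength \cite{Due23}, whereas damping takes $1/\varepsilon^3$
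periods.
In this Letter we prove the fourth-power law at any finite contrast, together
with the lineshape and the exact coefficient.

The solid is a three-dimensional elastic continuum of density $\rho(x)$ and
stiffness tensor $C(x)$.
Both are functions of the points of a homogeneous marked Poisson process that
lie within unit distance of $x$.
The rule is the same at every $x$, and the resulting statistics are invariant
under rotations and reflections.
We assume $\rho_-\le\rho\le\rho_+$ and $c_-|e|^2\le e:C:e\le c_+|e|^2$ for
symmetric $e$, with {\em arbitrary} positive constants.
This allows for dense overlapping inclusions, anisotropic grains, and local
resonators such as heavy cores in soft shells.
The mean density is $\bar\rho$ and the macroscopic sound velocities are
$v_{\rm L}$ and $v_{\rm T}$.

Let $H=-\nabla\cdot C:\nabla$ and $G(z)=(H-z\rho)^{-1}$.
Disorder averages are denoted by bars or brackets.
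By isotropy every averaged operator is a Fourier multiplier that is diagonal in
the longitudinal and transverse projectors $\Pi_n$, $n={\rm L,T}$.
Fix a branch, of velocity $v$, unit polarization $p$, and wave vector
$Q\hat q$.
The corresponding element of $\bar G$ is
$g(Q,z)=\int dm(\omega)/(\omega^2-z)$, where $m$ is a positive measure on
$\omega\ge0$.
The thermal displacement spectrum probed by Brillouin scattering is
proportional to $dm/\omega^2$.

The static input is obtained by periodically repeating the points of a cube of
volume $V$.
Let $\rho_V$ be the mean density of this sample and $C_V$ its fully relaxed
modulus tensor.
Split the stress $\sigma=C_V:(p\otimes\hat q)$ into $P\,{\bf 1}+s$, with $s$
traceless, and define
\begin{equation}
\begin{gathered}
\Delta_\rho=\lim_{V\to\infty}V\Var\rho_V,\qquad
\Delta_P=\lim_{V\to\infty}V\Var P,\\
\Delta_s=\lim_{V\to\infty}V\sum_{ij}\Var s_{ij}.
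\end{gathered}
\label{var}
\end{equation}

Our result is the following theorem.
{\em The limits (\ref{var}) exist, and there is a frequency
$\Omega=vQ[1+o(1)]$ such that, as $Q\to0$, for all $t_1<t_2$,}
\begin{equation}
\bar\rho\,m\Big\{t_1\le\frac{\omega-\Omega}{\Omega^4}\le t_2\Big\}
\to\frac1\pi\int_{t_1}^{t_2}\frac{A\,dt}{t^2+A^2},
\label{lor}
\end{equation}
{\em where}
\begin{multline}
A=\frac1{8\pi\bar\rho^2}\bigg[
\frac{\Delta_P+\frac2{15}\Delta_s}{v^2v_{\rm L}^5}
+\frac{\Delta_s}{5v^2v_{\rm T}^5}\\
+\frac{\Delta_\rho}3\Big(\frac1{v_{\rm L}^3}+\frac2{v_{\rm T}^3}\Big)\bigg].
\label{A}
\end{multline}
Thus $\Gamma=[A+o(1)]\Omega^4$.
If $A=0$, Eq.~(\ref{lor}) means convergence to a Dirac peak.
Equation (\ref{A}) has the form of the Born approximation \cite{Wea90}, with
relaxed velocities and variances in place of bare ones.
The theorem says that this replacement accounts for all orders of multiple
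scattering.

The proof uses three published facts.

(i) {\em Homogenization} \cite{Jik94}.
For each constant matrix $\xi$ there is a displacement $\xi x+\phi_\xi$
annihilated by $H$, with $\phi_\xi$ sublinear and $\nabla\phi_\xi$ stationary.
We write its gradient as $\Phi\xi$.
When the microstructure is shrunk, the solution $u$ of a coercive problem tends
to the solution $u^0$ for the uniform medium $\av{C\Phi}$, $\bar\rho$.
For smooth $u^0$, also $\nabla u-\Phi\nabla u^0\to0$.
Both limits hold in mean square over space and disorder.

(ii) {\em Large-scale regularity}, valid for linear elasticity \cite{Glo20}.
There is a stationary random radius $r_*\ge1$, with all moments finite, with
the following property.
If $Hu=0$ in a ball of radius $r'$, the mean of $|\nabla u|^2$ over a
concentric ball of radius $r\in[r_*,r']$ is at most a constant times its mean
over the large ball.
The mean of $|\Phi|^2$ is bounded on balls of radius $r\ge r_*$.

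(iii) {\em Concentration} \cite{Bou05}.
If $X$ is a function of independent variables and $X^b$ is its value after
redrawing the $b$-th one, then for $q\ge2$ the moments obey
$\|X-\bar X\|_q\le c_q\|(\sum_b|X-X^b|^2)^{1/2}\|_q$.

The idea is to eliminate all lengths below the wavelength exactly.
We show that the operator which remains is {\em weakly} random, with a noise
fixed by (\ref{var}), and then solve its Dyson equation with a controlled
error.

From now on lengths are measured in units of $1/Q$.
The wave vector is then 1 and the disorder has range $\varepsilon=Q$.
The small parameter is $\lambda=\varepsilon^{3/2}$.
We write $z=E+i\eta$, with $E$ near $v^2$ and $\lambda^2\lesssim\eta\le1$.
Constants implied by $\lesssim$, and decay rates $\kappa>0$, do not depend on
$\lambda$.
A term is {\em negligible} if it is smaller than every power of $\lambda$.
Following \cite{Erd13}, $X\prec Y$ means that, for every $\delta>0$,
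$|X|\le\lambda^{-\delta}Y$ except with negligible probability, uniformly in the
arguments.
All kernels below, and their gradients, are bounded by powers of $1/\lambda$.
Such bounds are therefore equivalent to bounds on all moments, and they hold
simultaneously throughout any region of polynomial size.
Polarization indices are left implicit.

The elimination is of block-spin type \cite{Bal83}.
Let $J$ be the convolution with a real, smooth, radial function $j$ of compact
support, and let $K=J^2$, with symbol $K(k)\ge0$.
Korn's inequality gives $H\ge-\frac12c_-\nabla^2$, and $K(k)$ can be made
large on any given ball.
We fix $j$ so that $H-z\rho+K$ is coercive on $H^1$, uniformly for $z$ in a
disc about 0 that amply contains the values of interest, and so that $K>0$ at
the wave numbers $\sqrt E/v_n$.
Set
\begin{equation}
R=(H-z\rho+K)^{-1},\quad T=JRJ,\quad \cG=JGJ.
\end{equation}
From $G=R+RKG$ one obtains the exact relation
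\begin{equation}
F\equiv1+\cG=(1-T)^{-1},\qquad\|F\|\lesssim1/\eta.
\end{equation}

The Combes--Thomas argument \cite{Com73} gives
$|\cG(x,y)|\lesssim\eta^{-1}e^{-\kappa\eta|x-y|}$, so only polynomial distances
matter.
By coercivity it also shows that $u_x=Rj(\cdot-x)$ decays as
$e^{-\kappa|\cdot-x|}$ in local $H^1$ norm.
For two media, the second one primed,
\begin{multline}
(T-T')(x,y)=-\int\big[\nabla u_x:(C-C'):\nabla u'_y\\
-z(\rho-\rho')\,u_x\cdot u'_y\big].
\label{diff}
\end{multline}
Hence $T$ is local.
Up to negligible terms, the row $T(x,\cdot)$ is supported within
$\ell=\ln^2\lambda$ of $x$ and depends only on the Poisson points within $\ell$
of $x$.

By (i), to which $K$ adds only a compact perturbation,
\begin{equation}
1-\bar T_n(k,z)\to
\frac{\bar\rho(v_n^2k^2-z)}{\bar\rho(v_n^2k^2-z)+K(k)}.
\label{hom}
\end{equation}
Derivatives converge too, since $\bar T_n$ is analytic and uniformly bounded in
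$z$ and in a strip of $k$.
It is real for real $z$ and small at large $k$.
Thus at $\eta=0$ the left side has a single simple zero $k_n\to\sqrt E/v_n$,
and in general
\begin{equation}
|1-\bar T_n|\gtrsim\eta+\min(1,|k-k_n|).
\label{low}
\end{equation}

We first show that $W=T-\bar T$ is small.
Divide space into cubic cells $b$ of side $\varepsilon$ and center $x_b$.
Redrawing the points in $b$ changes the medium only in the ball $b^*$ of radius
$2\varepsilon$ about $x_b$.
We claim that
\begin{equation}
\|u_x\|_{H^1(b^*)}\lesssim\lambda\,r_*(x_b)^{3/2}\,\nu,\qquad
\nu=e^{-\kappa|x-x_b|}.
\label{lip}
\end{equation}
Indeed $Hu_x=h$ with $h=j(\cdot-x)+(z\rho-K)u_x$, and Sobolev's inequality gives
$\|h\|_{L^6}\lesssim\nu$ on the unit ball about $x_b$.
For $i\ge0$, let $w_i$ be the finite-energy response to the part of $h$ between
radii $2^{-i-1}$ and $2^{-i}$.
That part has $L^{6/5}$ norm $\lesssim2^{-2i}\nu$, so that
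$\|\nabla w_i\|_{L^2}\lesssim2^{-2i}\nu$.
On a ball of radius $r\in[\varepsilon r_*,1]$ the root mean square of
$\nabla w_i$ is then $\lesssim2^{-i/2}\nu$.
This is immediate if $r\ge2^{-i-1}$ and follows from (ii) otherwise.
These bounds are summable, and (ii) also applies to $u_x-\sum_iw_i$.
The root mean square of $\nabla u_x$ is thus $\lesssim\nu$, and so is that of
$u_x$ by Poincar\'e's inequality on dyadic balls.
The choice $r=2\varepsilon r_*$ gives (\ref{lip}), which is trivial if
$2\varepsilon r_*>1$.

The redrawn medium has the same law as the original one.
By (\ref{diff}) and (\ref{lip}), all moments of $(T-T^b)(x,y)$ are
$\lesssim\lambda^2e^{-\kappa|x-x_b|-\kappa|y-x_b|}$.
There are $\lambda^{-2}$ cells per unit volume.
Order them lexicographically, and let $\av{\cdot}_b$ be the average conditional
on all cells up to and including $b$.
Then $W=\sum_b\av{T-T^b}_b$ is an orthogonal sum.
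Together with (iii) this yields
\begin{equation}
W(x,y)\prec\lambda,\quad
|\av{W(x,y)W(x',y')}|\lesssim\lambda^2e^{-\kappa L},
\label{W}
\end{equation}
where $L$ is the diameter of the four points.
The same bounds hold for derivatives in $x$, $y$, and $z$.

Next we identify the limit of this covariance.
The mechanism is that found for static scalar problems in \cite{Due20}.
Define
\begin{equation}
c_b=\varepsilon^{-3}\!\int\Phi^{\sf T}(C-C^b)\Phi^b,\quad
\varrho_b=\varepsilon^{-3}\!\int(\rho-\rho^b).
\end{equation}
In (\ref{diff}), replace $u_x$ and $\nabla u_x$ on $b^*$ by $u_x^0(x_b)$ and
$\Phi\nabla u_x^0(x_b)$, and do likewise in the redrawn medium.
Let $\lambda a_b$ be the $L^2(b^*)$ norm of the error in one such replacement.
By (i), $\lambda^2\sum_b\av{a_b^2}\to0$.
By (\ref{lip}) and (ii), all moments of $a_b$ are $\lesssim\nu$, so
interpolation gives $\lambda^2\sum_b\av{a_b^4}\to0$.
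By the Schwarz inequality,
\begin{equation*}
T-T^b=-\lambda^2\big[\nabla u_x^0:c_b:\nabla u_y^0
-z\varrho_b\,u_x^0\cdot u_y^0\big](x_b)
\end{equation*}
up to errors whose mean squares sum to $o(\lambda^2)$.
The pair $(\av{c_b}_b,\av{\varrho_b}_b)$ has a covariance ${\cal C}$ that
depends neither on $b$ nor on $\varepsilon$.
The orthogonal sum is now a Riemann sum.
The covariance of $W/\lambda$ therefore tends to that of
\begin{equation}
\int\big[\nabla u_x^0:\delta C:\nabla u_y^0-z\,\delta\rho\,u_x^0\cdot u_y^0\big],
\label{white}
\end{equation}
where $(\delta C,\delta\rho)$ is a white noise of covariance ${\cal C}$.

The same ${\cal C}$ governs the periodic samples.
In the original units, let $\Phi_V$ be the periodic counterpart of $\Phi$.
Testing the equilibrium equation of each medium with the solution of the other
gives
\begin{equation*}
V(C_V-C_V^b)=\int\Phi_V^{\sf T}(C-C^b)\Phi_V^b,
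\end{equation*}
while $V(\rho_V-\rho_V^b)=\varrho_b$.
On any ball of radius $V^{1/3}/3$ the periodic medium has the law of the
infinite one.
Hence (ii) and the energy estimate bound all moments of
$\|\Phi_V\|_{L^2(b^*)}$.
By (i), the periodic and the infinite-medium $\phi_\xi$, with their means
removed, are both $o(V^{1/3})$ in root mean square over the cube \cite{Bou04}.
Their difference is annihilated by $H$ in the interior, so Caccioppoli's
inequality gives $\Phi_V-\Phi\to0$ in mean square.
The argument of the last paragraph now shows that
$V\,{\rm Cov}(C_V,\rho_V)\to{\cal C}$.
In particular the limits (\ref{var}) exist.

We turn to the Dyson equation.
Suppose that $(\cG-\bar\cG)(x,y)\prec D$.
We claim that, uniformly in $k$,
\begin{equation}
\begin{gathered}
[1-\bar T_n(k)-\Sigma_n(k)]\,\bar F_n(k)=1+\theta_n(k),\\
\Sigma=\av{W\bar FW},\qquad\theta_n\prec\lambda^2D/\eta.
\end{gathered}
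\label{dyson}
\end{equation}
Since $(1-\bar T)\bar F-\av{WF}=1$, we must evaluate $\av{WF\psi}$ at the
origin for a unit plane wave $\psi$.
Let a prime denote the medium redrawn in the ball of radius $3\ell$ about the
origin.
The row $W(0,\cdot)$ has zero mean and, by locality, is independent of the
primed medium.
Using $F-F'=F(W-W')F'$ we find, at the origin and up to negligible terms,
\begin{equation*}
\av{WF\psi}=\av{WF(W-W')F'\psi}.
\end{equation*}
Write the middle factor as $F=\bar F+(\cG-\bar\cG)$.

The kernel $W-W'$ is confined to within $4\ell$ of the origin.
Also $\av{|F'\psi(y)|^2}\lesssim\eta^{-2}$, by stationarity and the norm bound
applied to broad wave packets.
The part containing $\cG-\bar\cG$ is therefore $\prec\lambda^2D/\eta$.

In the part containing $\bar F$, average first at fixed primed medium.
The term with $W'$ vanishes.
The other involves the conditional average of $W(0,\cdot)\otimes W(y,\cdot)$,
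which equals the full average.
Indeed, for $|y|\le2\ell$ both rows depend only on points that were redrawn,
and for $|y|>2\ell$ both averages are zero.
What remains is $\Sigma\bar F\psi$, which proves (\ref{dyson}).
Note that by (\ref{W}) both $\Sigma_n(k)$ and $\partial_k\Sigma_n(k)$ are
$\lesssim\lambda^2(1+\sup|\bar\cG(x,y)|)$.

At $\eta\sim\lambda^2$, the scale of the linewidth, Eq.~(\ref{dyson}) is useful
only if $D\ll1$.
As in the work of Black, Drogin, and Hern\'andez on the Anderson model
\cite{Bla25}, this will follow from a fourth-power bound.
For $Y\ge1$, and provided $\cG\prec1/\lambda$,
\begin{equation}
\int|\cG(w,x)|^4dw\prec Y\quad\Longrightarrow\quad
\cG-\bar\cG\prec\lambda\sqrt Y.
\label{four}
\end{equation}
To see this, redraw a {\em unit} cube $B$ and put $\tau=T-T^B$.
Then $\cG-\cG^B=F(\tau-\tau F^B\tau)F$.
The middle kernel is $\prec\lambda$ and is confined to the $\ell$-neighborhood
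$B_\ell$ of $B$.
Since $\cG(x,w)=\cG(w,x)^{\sf T}$, we have
$(\cG-\cG^B)(x,y)\prec\lambda\chi_x\chi_y$ up to negligible terms, where
$\chi_x={\bf 1}_{x\in B_\ell}+\int_{B_\ell}|\cG(w,x)|dw$.
H\"older's inequality gives $\sum_B\chi_x^4\prec Y$, and (iii) gives
(\ref{four}).

We also need the Ward identity $\Imm G=\eta\,G^*\rho G$, which implies
\begin{equation}
\int|\cG(w,x)|^2dw\lesssim|\cG(x,x)|/\eta,
\label{ward}
\end{equation}
and, for $z_1=E+iN\eta$ with $N\ge1$,
\begin{equation}
\cG(z)-\cG(z_1)=(z-z_1)\,JG(z_1)\rho\,G(z)J.
\label{step}
\end{equation}
By the spectral theorem,
$\|\sqrt\rho\,G(z)f\|\le N\|\sqrt\rho\,G(z_1)f\|$ for any $f$.
With the Ward identity, (\ref{step}) then shows that $\cG(z_1)\prec1$ implies
$\cG(z)\prec N$.

Fix a small $\delta>0$ and take $N=\lambda^{-\delta}$.
We prove that
\begin{equation}
\cG(x,y)\prec\frac1{1+|x-y|}+\lambda
\qquad\text{for }\eta\ge\lambda^2N^2.
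\label{law}
\end{equation}
It is enough to deduce this from the weaker bound $\cG\prec N$.
That bound is trivial for $\eta\ge1/N$, and (\ref{law}) at $N\eta$ supplies it
at $\eta$, so finitely many steps cover the range.

Assume then that $\cG\prec N$.
In (\ref{dyson}) we have $\Sigma_n\prec\eta/N$ and $\theta_n\prec1/N$, whence
$|\bar F_n|\lesssim|1-\bar T_n|^{-1}$.
Moreover $|\bar\cG_n(k)|\lesssim K(k)/\eta$ is negligible once $k$ exceeds any
fixed positive power of $1/\lambda$.
By (\ref{low}), $\int(k+k^2)|\bar\cG_n|dk\prec1$.
The angular average of $e^{ik\cdot x}\Pi_n$ is $\lesssim(1+k|x|)^{-1}$, so that
$\bar\cG(x,y)\prec(1+|x-y|)^{-1}$.
If now $\cG-\bar\cG\prec D$, then
$|\cG|^4\prec|\bar\cG|^4+D^2|\cG|^2$.
By (\ref{ward}) we may take $Y=1+D^2N/\eta$, and (\ref{four}) replaces $D^2$ by
$\lambda^2+D^2/N$.
Starting from $D=N$, finitely many repetitions give $D=\lambda$.
This proves (\ref{law}).

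Now let $\eta/\lambda^2$ lie in a compact subset of $(0,\infty)$.
We apply (\ref{law}) at a point $z_1$ whose imaginary part exceeds $\eta$ by an
arbitrarily small power of $1/\lambda$.
This gives $\cG(z)\prec1$.
For any set $S$ of volume $|S|$ in the polynomial region, Schur's test applied
to (\ref{law}) gives
$\|{\bf 1}_S\Imm\cG(z_1){\bf 1}_S\|\prec|S|^{2/3}+\lambda|S|$.
By the Ward identity this norm equals
$\Imm z_1\,\|{\bf 1}_SJG(z_1)\sqrt\rho\|^2$.
Inserting it in (\ref{step}), we obtain at $z$
\begin{equation}
\int_S|\cG(w,x)|^2dw\prec|S|^{2/3}+\lambda|S|,
\label{set}
\end{equation}
for all $S$ simultaneously.
Choose for $S$ the set where $|\cG(w,x)|>\lambda^{1/3}$.
Then (\ref{set}) forces $|S|\prec\lambda^{-2}$, and hence
$\int_S|\cG|^4\prec\lambda^{-4/3}$.
By (\ref{ward}) the complement contributes
$\prec\lambda^{2/3}/\eta\sim\lambda^{-4/3}$ as well.
Equation (\ref{four}) gives $D=\lambda^{1/3}$.
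Thus $\theta_n\prec\lambda^{1/3}$, and the Dyson equation is asymptotically
exact on the scale of the linewidth.

It remains to solve it, for $E\to v^2$.
In $\Sigma$ we may replace $W(z)$ by the self-adjoint $W(E)$.
The change is $\prec\lambda^2\eta$ and is absorbed in $\theta_n$.
Then, for either polarization,
\begin{equation}
\Sigma(k)=\lambda^2\sum_n\int_0^\infty U_n(k,k')\,\bar F_n(k')\,dk'.
\label{sigma}
\end{equation}
Here $U_n\ge0$ is $k'^2/2\pi^2$ times the angle-averaged power spectrum of
$W/\lambda$ for scattering into branch $n$.
By (\ref{W}) it is smooth and rapidly decreasing, uniformly in $\lambda$.
As $\Imm\bar F_n\ge0$, also $\Imm\Sigma\ge0$.

Put $d_n=1-\bar T_n-\Sigma_n$, so that $\bar F_n=(1+\theta_n)/d_n$.
By (\ref{hom}), the real part of $d_n$ has one zero, at $k_n+o(1)$, with slope
$\beta_n+o(1)$, where $\beta_n=2\bar\rho v_n^2k_n/K(k_n)$.
Near this zero $-\Imm d_n\gtrsim\eta$, while $\Imm d_n$ and its $k$-derivative
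are $\prec\lambda^2$.
Therefore $\int U_n|d_n|^{-1}dk'\prec1$, and $\theta_n$ contributes
$o(\lambda^2)$ to (\ref{sigma}).
Within a distance $\lambda$ of the zero, $\Imm(1/d_n)$ is a Lorentzian of area
$\pi/\beta_n$, up to a factor $1+o(1)$.
The remaining $k'$ contribute $\prec\lambda$ to its integral.
Hence
\begin{equation}
\lambda^{-2}\Imm\Sigma(1)=\pi\sum_nU_n(1,k_n)/\beta_n+o(1).
\end{equation}

On shell, the Fourier amplitude of $u^0$ in (\ref{white}) has modulus
$K^{-1/2}$.
Thus $U_n(1,k_n)\to k_n^2S_n/[2\pi^2K(1)K(k_n)]$, with $k_n=v/v_n$.
The quantity $S_n$ is the mean square of
$\Pi_n(k_n\,\delta\sigma\,\hat k-v^2\delta\rho\,p)$, taken with the covariance
${\cal C}$ and averaged over the outgoing direction $\hat k$, where
$\delta\sigma=\delta C:(p\otimes\hat q)$.
The cross term is odd in $\hat k$ and drops out.
The angular averages of $(\hat k\cdot\sigma\hat k)^2$ and $|\sigma\hat k|^2$ are
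$P^2+\frac2{15}|s|^2$ and $P^2+\frac13|s|^2$.
Therefore
\begin{align*}
S_{\rm L}&=k_{\rm L}^2(\Delta_P+\tfrac2{15}\Delta_s)+\tfrac13v^4\Delta_\rho,\\
S_{\rm T}&=\tfrac15k_{\rm T}^2\Delta_s+\tfrac23v^4\Delta_\rho,
\end{align*}
and
\begin{equation}
\frac{K(1)\Imm\Sigma(1)}{\lambda^2}\to\gamma
=\sum_n\frac{v\,S_n}{4\pi\bar\rho v_n^3}=2\bar\rho v^5A.
\end{equation}

Finally we drop the index of the incident branch and set $k=1$.
Since $g=(\bar F-1)/K$, we have $-1/g=-Kd/(1-d+\theta)$.
Let $E_0\to v^2$ be the real zero of $1-\bar T(1,E)$, and restrict to
$|E-E_0|\le2\lambda^{1.9}$.
There $d=O(\lambda^{1.9})$, so that $-1/g=-Kd+o(\lambda^2)$.
By (\ref{hom}), $K\partial_z\bar T\to\bar\rho$, which gives
\begin{equation}
\Imm(-1/g)=\bar\rho\eta+\gamma\lambda^2+o(\lambda^2).
\label{im}
\end{equation}
At $\eta=\lambda^2$ the real part of $1/g$ has opposite signs at
$E_0\pm\lambda^{1.9}$, so it vanishes at some $E_*$ between them.
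An analytic function is fixed by its imaginary part and by its real part at one
point.
It follows that, for all $\Imm\zeta>0$,
\begin{equation}
\lambda^2g(1,E_*+\lambda^2\zeta)\to-1/(\bar\rho\zeta+i\gamma).
\end{equation}
The left side is the Stieltjes transform of $m$ in the variable
$(\omega^2-E_*)/\lambda^2$.
The right side is that of a Lorentzian of weight $1/\bar\rho$ and half-width
$\gamma/\bar\rho$.
Convergence of the transforms implies that of the measures on bounded
intervals.
In the original units, $\Omega=Q\sqrt{E_*}$ and the half-width in frequency is
$Q^4\gamma/2\bar\rho v=A(vQ)^4$ to leading order.
This completes the proof.

We now return to the question of Ref.~\cite{Kap21}, in three dimensions.
Let $M$ be the $5\times5$ block of $\delta C$ that acts on traceless strains.
Let $\Delta_\mu$ be the limit of $V\Var(C_V)_{xyxy}$, averaged over the
orientation of the axes.
Let $\Delta_0\le\Delta_\mu$ be the corresponding limit for the
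orientation-averaged shear modulus, whose fluctuation is $\tr M/10$.
As $A$ is isotropic, (\ref{A}) may be averaged over orientations.
The only quartic invariant of a traceless strain $e$ is $|e|^4$, so this
average equals that over the unit sphere in five dimensions.
It gives $4\Delta_\mu=\av{2\tr M^2+(\tr M)^2}/35$.
For a transverse wave,
$\Delta_s=\av{\tr M^2}/10=7\Delta_\mu-5\Delta_0$.
For a longitudinal wave, $M$ contributes $4/3$ of this, and its cross term with
the dilatation averages to zero.
The remaining contributions are nonnegative, so both $v_{\rm T}^2A_{\rm T}$ and
$\frac34v_{\rm L}^2A_{\rm L}$ are at least
\begin{equation}
\frac{7\Delta_\mu-5\Delta_0}{120\pi\bar\rho^2}
\Big(\frac2{v_{\rm L}^5}+\frac3{v_{\rm T}^5}\Big),
\label{shear}
\end{equation}
with equality when only $M$ fluctuates.
Even then, and at given velocities, the ratio of the damping to $\Delta_\mu$
depends on the anisotropy of the fluctuations, within a factor $7/2$.
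A scalar random shear modulus, for which $\Delta_0=\Delta_\mu$, gives the
smallest value.
Components of the modulus that vanish on average also appear, with unrelaxed
moduli, in the approximate formula of Ref.~\cite{Sza22}.

The result reconciles Refs.~\cite{Car19,Sza22} with Ref.~\cite{Kap21}.
Nonaffine motion may well dominate the damping, and its whole effect is
contained in the {\em relaxed} moduli.
The same holds for local resonators, which below their resonance scatter through
their static response.
In this limit, resonance and Rayleigh scattering are one mechanism.
An asymptotic exponent above 4 requires $\Delta_\rho=\Delta_P=\Delta_s=0$, that
is, a density and moduli that are both hyperuniform.
Otherwise a steeper slope can only be a finite-frequency effect.

For orientation only, one can extrapolate (\ref{shear}) to the crossover of
densified silica at $Q\simeq2$ nm$^{-1}$ \cite{Ruf03}.
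Taking $v_{\rm L}/v_{\rm T}=1.7$ and the Ioffe-Regel condition
$2\Gamma=\Omega/\pi$, one needs $\Delta_\mu/\mu^2$ between 0.15 and 0.5 nm$^3$,
where $\mu=\bar\rho v_{\rm T}^2$.
This is a scatter of about 1 to 2\% in the shear modulus of 10 nm cubes, which a
static simulation could test.

The scope of the theorem should be kept in mind.
It is asymptotic and gives no rate of convergence, so it does not say how close
to the crossover the law persists, and the estimate above is not part of it.
It concerns harmonic continua with bounded contrast and short-ranged disorder.
Real glasses also have anharmonic damping, long-ranged stress correlations
\cite{Gel16}, and quasilocalized modes that extend to zero frequency
\cite{Buc92,Ler16}.
These lie outside our assumptions and may add to $\Gamma$.

In summary, for short-ranged disorder of any finite contrast, the
long-wavelength Brillouin line is a Lorentzian of half-width $A\Omega^4$, with
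neither a logarithm nor a term in $\Omega^2$.
The coefficient follows from static quantities alone.
Where the assumptions apply, a linewidth measured in the $\Omega^4$ regime thus
determines, in absolute units, a definite combination of the large-scale
elastic and density fluctuations of the solid.

\end{document}
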